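\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,url}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\title{Square-root growth for polynomials with zeros on the unit circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Erd\H{o}s asked how slowly $M_n=\max_{|z|=1}\prod_{j<n}|z-z_j|$ can grow when $z_0,z_1,\dots$ is a fixed sequence on the unit circle. We show that the answer is $\sqrt n$, up to a constant factor. There is a sequence with $M_n\le C\sqrt n$ for all $n\ge1$, and every sequence satisfies $(M_1\cdots M_N)^{1/N}\ge c\sqrt N$ for all $N\geq1$.
\end{abstract}

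\maketitle

\section{Introduction}

Let $z_0,z_1,\dots$ be complex numbers of modulus one, and put
\[
M_n:=\max_{|z|=1}\prod_{0\le j<n}|z-z_j|.
\]
For a single $n$ the roots of unity give $M_n=2$, but here one sequence has to serve every $n$. Erd\H{o}s \cite{Erd57} (see also \cite[Problem~4.1]{Hay74}) asked how slowly $M_n$ can grow. Wagner \cite{Wag} proved that $M_n$ is unbounded, and Beck \cite{Beck} proved that $\max_{n\le N}M_n>N^c$ for some $c>0$. A 2026 argument of Korsky and GPT-5.6, recorded at \cite{Blo}, gives $\sum_{n\le N}M_n\gg N^{5/4}/\sqrt{\log N}$. In the other direction, Erd\H{o}s gave a sequence with $M_n\le n+1$, and Linden \cite{Lin} gave one with $M_n\ll n^{1-c}$. These are the best bounds I know of, and they place the optimal exponent between $1/4$ and $1-c$. This note determines the exact order of growth.

Section~\ref{sec:upper} constructs a sequence with $M_n\ll\sqrt n$. One ingredient, the use of auxiliary bits, is adapted from the work of Alexeev, Putterman, Sawhney, Sellke and Valiant \cite[Section~3]{APSSV} on a different problem of Erd\H{o}s, about power sums. They perturb a rigid sequence by random bits and split each block of terms into a conditional mean and a centered fluctuation. Cancellation in the fluctuation then turns the sum over scales into a geometric series. Our use of bits differs in three ways. The rigid sequence is the golden rotation, which lets us use a theorem of Grepstad, Kaltenb\"ock and Neum\"uller \cite{GKN}. The bits are biased, so that the conditional mean of each block repairs the error left by the earlier ones. Finally, the bits are fixed by the rounding method of Beck and Fiala \cite{BF} instead of being drawn independently, which avoids a logarithmic loss.

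Section~\ref{sec:lower} proves that the geometric mean of $M_1,\dots,M_N$ is always $\gg\sqrt N$. The first step, evaluating a smoothed logarithm of the $n$th polynomial at the next zero and summing over $n$, is taken from the Korsky--GPT argument. The new step is to repeat it on shorter and shorter arcs, with summable errors.

\subsection*{Comment on the use of AI}
This note was written by an AI model and has not been refereed. The account of earlier work, including the 2026 result, is given from memory. Apart from textbook facts, the proofs rely on one outside result, Theorem~\ref{thm:GKN}.

\subsection*{Correspondence to the Erd\H{o}s problems website}
The question is Problem~119 of \cite{Blo}. Its last part asks for a bound $\sum_{n\le N}M_n>N^{1+c}$. By the two theorems below, this sum is always $\gg N^{3/2}$, and that order is attained.

\subsection*{Notation}
Let $\TT=\mathbb R/\ZZ$ and $e(x)=e^{2\pi ix}$, and let $\|x\|$ be the distance from $x$ to $\ZZ$. Write $z_j=e(x_j)$. For $t>0$ put
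\begin{equation}\label{eq:L}
\begin{split}
L_t(x):=\log|1-e^{-2\pi t}e(x)|
&=-\sum_{m\ge1}\frac{e^{-2\pi mt}}{m}\cos 2\pi mx\\
&=\log2-\pi t+\tfrac12\log(\sinh^2\pi t+\sin^2\pi x),
\end{split}
\end{equation}
and
\[
u_n(x,t):=\sum_{j<n}L_t(x-x_j).
\]
For $t\le1$ we have $|L_t''(x)|\ll(t+\|x\|)^{-2}$. The maximum principle and \eqref{eq:L} give
\begin{equation}\label{eq:max}
\max_x u_n(x,t)\le\log M_n\le\max_x u_n(x,t)+\pi tn .
\end{equation}
Since $u_n(\cdot,t)$ has mean zero, $M_n\ge1$.

\section{A perturbed golden sequence with square-root growth}\label{sec:upper}

For the golden rotation, $u_n$ is the difference of two translates of one function whose maximum is $\frac12\log n+O(1)$. One translate moves with $n$ and the other stays fixed. We cancel the fixed one by shifting some of the points $x_j$ through a distance of order $1/j$.

\subsection{Statement and reformulation}

\begin{theorem}\label{thm:upper}
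There is a sequence on the unit circle such that $M_n\ll\sqrt n$ for all $n\ge1$.
\end{theorem}

Let $\alpha=(\sqrt5-1)/2$. Let $g(x)=\frac12-\{x\}$ be the sawtooth function, whose derivative is the unit mass at $0$ minus Lebesgue measure. Let $G$ be the real distribution on $\TT$ with $\widehat G(0)=0$ and
\[
\widehat G(m)=\frac{\widehat g(m)}{e(-m\alpha)-1}\qquad(m\ne0),
\]
so that $G(\cdot-\alpha)-G=g$. The smooth function $V_t:=L_t'*G$ satisfies
\begin{equation}\label{eq:V}
V_t(x-\alpha)-V_t(x)=L_t(x),
\qquad
\widehat{V_t}(m)=\frac{e^{-2\pi|m|t}}{2|m|(1-e(-m\alpha))}\quad(m\neq0).
\end{equation}
Suppose that $I_j$ is an arc with right endpoint $j\alpha$ and that $\eps_j\in\{0,1\}$. Let $x_j$ be the left endpoint of $I_j$ if $\eps_j=1$, and the right endpoint otherwise. Then $L_t(x-x_j)-L_t(x-j\alpha)=\eps_j(L_t'*\one_{I_j})(x)$, and telescoping gives
\begin{equation}\label{eq:main}
u_n(\cdot,t)=V_t(\cdot-n\alpha)-L_t'*\Big(G-\sum_{j<n}\eps_j\one_{I_j}\Big).
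\end{equation}
The aim is to keep the last term bounded when $t\asymp1/n$.

\subsection{The golden rotation}

We use three standard facts about $n$ consecutive points of an orbit $(x+j\alpha)_{j\in\ZZ}$.
\begin{enumerate}
\item[(G1)] They are $\gg1/n$ apart, since $\|m\alpha\|\gg1/|m|$. So an arc of length $\ell$ contains $O(1+n\ell)$ of them.
\item[(G2)] If $n$ is a Fibonacci number, then $\|n\alpha\|\le1/n$, and an arc of length $\ell$ contains $n\ell+O(1)$ of them.
\item[(G3)] For every $n$, an arc of length $\ell$ contains $n\ell+O(\log(2+n\ell))$ of them.
\end{enumerate}
For (G3), write $n$ as a sum of distinct Fibonacci numbers. Apply (G2) to each one exceeding $1/\ell$, and (G1) to the rest together. The deeper input is the main theorem of \cite{GKN}.

\begin{theorem}[Grepstad--Kaltenb\"ock--Neum\"uller]\label{thm:GKN}
$\displaystyle\liminf_{n\to\infty}\prod_{j=1}^n|2\sin\pi j\alpha|>0$.
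\end{theorem}

No factor vanishes, so these products are bounded below uniformly in $n$.

\begin{lemma}\label{lem:transfer}
Let $0<t\le1$, let $v$ be a smooth function on $\TT$ of mean zero, and put $\kappa=v(\cdot-\alpha)-v$. If
\[
|\kappa(x)|\ll t+\frac{t^2}{(t+\|x\|)^2}
\qquad\text{and}\qquad
|\widehat\kappa(m)|\ll\frac{t}{(1+t|m|)^3},
\]
then $\|v\|_\infty\ll1$.
\end{lemma}

\begin{proof}
By (G1), $\sum_{1\le|m|\le K}\|m\alpha\|^{-2}\ll K^2$. Summing over dyadic ranges of $m$ gives
\[
\|v\|_2^2+t^2\|v'\|_2^2\ll t^2\sum_{m\ne0}(1+t|m|)^{-4}\|m\alpha\|^{-2}\ll1.
\]
Fix $x$. The points $x+j\alpha$ with $0\le j\le1/t$ lie in disjoint arcs of length $\asymp t$. On such an arc $I$ we have $\sup_I|v|^2\ll t^{-1}\int_I(|v|^2+t^2|v'|^2)$. Hence $\sum_j|v(x+j\alpha)|^2\ll1/t$, and one of the values $v(x+j\alpha)$ is $O(1)$. It differs from $v(x)$ by at most $\sum_j|\kappa(x+j\alpha)|\ll1$.
\end{proof}

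Fix a smooth even function $\sigma\ge0$ with support in $[-1,1]$ and integral $1$. For $0<t\le1/4$ put $\sigma_t(x)=t^{-1}\sigma(x/t)$ and $G_t=\sigma_t*G$.

\begin{lemma}\label{lem:golden}
For $0<s\le t\le1/4$ the following hold.
\begin{enumerate}
\item $\|V_t''\|_\infty\ll t^{-2}$.
\item $\max V_t\le\frac12\log(1/t)+O(1)$.
\item $\|G_t'\|_\infty\ll1/t$ and $\|G_s-G_t\|_\infty\ll\log(t/s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply Lemma~\ref{lem:transfer} to $v=t^2V_t''$, for which $\kappa=t^2L_t''$.

For (2), recall that $\operatorname{Re}\frac1{1-z}=\frac12$ when $|z|=1$ and $z\ne1$. So \eqref{eq:V} gives
\[
V_t(0)=-\tfrac12L_t(0)=\tfrac12\log(1/t)+O(1).
\]
For $0\le n\le1/t$, we get from \eqref{eq:V}, \eqref{eq:L} and Theorem~\ref{thm:GKN} that
\[
V_t(n\alpha)-V_t(0)=-\sum_{j=1}^nL_t(j\alpha)\le\pi tn-\sum_{j=1}^n\log|2\sin\pi j\alpha|\le O(1).
\]
By (G2), one of these points $n\alpha$ is within $O(t)$ of a point where $V_t$ is maximal. There $V_t'=0$, so (1) implies (2).

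For (3), note that $\partial_xG_t=\sigma_t*G'$ and $\partial_tG_t=-\widetilde\sigma_t*G'$, where $\widetilde\sigma(x)=x\sigma(x)$. For $\zeta\in\{\sigma,\widetilde\sigma\}$, apply Lemma~\ref{lem:transfer} to $v=t\,\zeta_t*G'$, for which $\kappa(x)=\zeta(x/t)-t\int\zeta$. Both derivatives are therefore $O(1/t)$.
\end{proof}

\subsection{Biased bits}

In the next lemma one may think of $\eps_j$ as a coin with bias $\beta_j$. Independent tosses and a union bound would cost a factor $\sqrt{\log N}$, so we use the argument of \cite{BF}.

\begin{lemma}\label{lem:round}
Let $B$ be an interval of $N$ integers, and let $\beta_j\in[0,1]$ for $j\in B$. There are $\eps_j\in\{0,1\}$ such that, for every interval $J\subseteq B$ and every arc $I$,
\[
\Big|\sum_{j\in J,\ j\alpha\in I}(\eps_j-\beta_j)\Big|\ll(1+N|I|)^{2/3}.
\]
\end{lemma}

\begin{proof}
Let $2^s\le N<2^{s+1}$. For $0\le i\le s$, cut $\TT$ into dyadic arcs of length $2^{i-s}$, and cut $B$ into $O(2^{i/2})$ intervals of length $O(N2^{-i/2})$. A \emph{cell of level $i$} is the set of $j$ in one such interval with $j\alpha$ in one such arc. By (G1) it has $O(2^{i/2})$ elements.

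Start from the vector $(\beta_j)$. Call a coordinate \emph{free} if it lies in $(0,1)$, and call a cell of level $i$ \emph{large} if it has more than $(i+2)^2$ free coordinates. If $m\ge1$ coordinates are free, there are at most $m\sum_i(i+2)^{-2}<m$ large cells. So we can move the free coordinates along a line, preserving the sum over every large cell, until one of them reaches $0$ or $1$. Repeat until no coordinate is free, and call the result $(\eps_j)$. The sum over a cell of level $i$ has changed by at most $(i+2)^2$.

If $I$ is a dyadic arc of length $2^{i-s}$, the sum in the lemma runs over $O(2^{i/2})$ whole cells and parts of two more. It is therefore $O(2^{i/2}(i+2)^2)=O(2^{2i/3})$. A general arc is a union of $O(1)$ dyadic arcs of each length $2^{i-s}\le|I|$ and two arcs of length at most $2^{-s}$. The last two contain $O(1)$ points, and summing over $i$ finishes the proof.
\end{proof}

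We need a norm that records this cancellation. For $0<\ell\le1/2$ let $\chi_\ell=\one_{(0,\ell)}-\one_{(-\ell,0)}$. For a bounded sequence $c=(c_j)_{j\in\ZZ}$ define
\[
[c]_N:=\sup\ (1+N\ell)^{-2/3}\Big|\sum_{j\in J}c_j\chi_\ell(y+j\alpha)\Big|,
\]
where the supremum is over $y\in\TT$, $0<\ell\le1/2$, and intervals $J$ of at most $N$ integers. For a bounded Borel function $w$ on $\TT$ define
\[
[w]_N:=\sup_{x\in\TT}\big[(w(x+j\alpha))_j\big]_N.
\]
These norms are translation invariant. Hence convolving $w$ with a measure multiplies $[w]_N$ by at most the total variation of the measure. Restricting $c$ to an interval does not increase $[c]_N$. Taking $|J|=1$ and $\ell\to0$ shows that $\|c\|_\infty\le[c]_N$.

\begin{lemma}\label{lem:norm}
The following hold.
\begin{enumerate}
\item $[1]_N\ll1$.
\item If $|b_j|\le A$, and $b$ has total variation at most $A$ on every interval of $N$ integers, then $[bc]_N\le2A[c]_N$.
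\item If $N'\ge N$, then $[c]_{N'}\ll(N'/N)^{1/3}[c]_N$.
\item Suppose $c$ is supported on an interval of at most $2N$ integers, $|\kappa|\le1$, and $\kappa$ is supported on an arc of length $\delta$. Then $w(x)=\sum_mc_m\kappa(x-m\alpha)$ satisfies
\[
\|w\|_\infty\ll(1+N\delta)\|c\|_\infty,\qquad[w]_N\ll(1+N\delta)[c]_N.
\]
\item If $|J|\le N$, then $\big|\sum_{j\in J}c_jL_{1/N}'(y+j\alpha)\big|\ll N[c]_N$. Also $\|L_{1/N}'*w\|_\infty\ll[w]_N$ for every $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from (G3), and (2) is summation by parts.

For (3) with $\ell\ge1/N$, cut $J$ into $O(N'/N)$ intervals of length at most $N$. For $\ell<1/N$, the sum has $O(1+N'\ell)$ nonzero terms, each at most $[c]_N$, and $(1+N'\ell)^{1/3}\ll(N'/N)^{1/3}$.

The first bound in (4) is (G1). For the second, write $w(x+j\alpha)=\sum_h\kappa(x+h\alpha)c_{j-h}$. When $j$ runs over $J$, only those $h$ in an interval of length $3N$ matter, and $O(1+N\delta)$ of them have $\kappa(x+h\alpha)\ne0$.

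For (5), put $t=1/N$. The function $L_t'$ is odd and vanishes at $1/2$, so $L_t'=-\int_0^{1/2}L_t''(\ell)\chi_\ell\,d\ell$. The first bound follows from
\[
\int_0^{1/2}(t+\ell)^{-2}(1+N\ell)^{2/3}\,d\ell\ll N.
\]
The second follows from the first, because
\[
(L_t'*w)(x)=-\frac1N\int_\TT\sum_{0\le j<N}w(x+y+j\alpha)L_t'(y+j\alpha)\,dy.\qedhere
\]
\end{proof}

\subsection{The construction}

Let $a$ be a large even integer and put $R=\alpha^{-a}$. Implied constants do not depend on $R$ unless this is indicated. With $F_n$ the Fibonacci numbers, set
\[
N_k:=F_{a(k+1)},\qquad\delta_k:=R^{-k},\qquad R_k:=N_k\delta_k.
\]
Then $N_k\asymp R^{k+1}$ and $R_k\asymp R$. The identity $F_n\alpha-F_{n-1}=-(-\alpha)^n$ gives $N_{k-1}\alpha\equiv-\delta_k\pmod1$.

Divide the nonnegative integers into consecutive blocks $B_1,B_2,\dots$ with $|B_k|=N_k$. For $j\in B_k$ let $I_j=[j\alpha-\delta_k,j\alpha)$, with midpoint $y_j=j\alpha-\delta_k/2$. The sequence is
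\begin{equation}\label{eq:seq}
x_j:=j\alpha-\eps_j\delta_k=(j+\eps_jN_{k-1})\alpha\qquad(j\in B_k),
\end{equation}
where the bits $\eps_j$ are chosen one block at a time, as follows.

Let $\iota_k$ be the indicator of $[-\delta_k/2,\delta_k/2)$, and let $\tau_k=\iota_k/\delta_k$. Once the bits in $B_1,\dots,B_{k-1}$ are known, put
\[
f_k:=\sum_{1\le i<k}\Big(\sum_{j\in B_i}\eps_j\one_{I_j}-\frac{R_i}2\Big),
\qquad
w_k:=\sigma_{\delta_k}*(G-f_k),
\qquad
\psi_k:=\frac12+\frac{\tau_k*w_k}{R_k}.
\]
Thus $w_k$ is the current error in \eqref{eq:main}, seen at resolution $\delta_k$. Provided that $\|w_k\|_\infty\le R_k/2$, we have $0\le\psi_k\le1$. We then obtain $(\eps_j)_{j\in B_k}$ from Lemma~\ref{lem:round} with $\beta_j=\psi_k(y_j)$.

Let $\eps^{(k)}$ and $\xi^{(k)}$ be the sequences equal to $\eps_j$ and $\eps_j-\beta_j$, respectively, on $B_k$, and to zero elsewhere. Lemmas~\ref{lem:round} and~\ref{lem:norm}(1) give
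\begin{equation}\label{eq:bits}
[\xi^{(k)}]_{N_k}\ll1,
\qquad
[\psi_k]_{N_k}+[\eps^{(k)}]_{N_k}\ll1+R^{-1}[w_k]_{N_k}.
\end{equation}

\subsection{A uniform estimate for the blocks}

\begin{proposition}\label{prop:blocks}
If $R$ is large enough, then $\|w_k\|_\infty\le R_k/2$ and $[w_k]_{N_k}\ll_R1$ for all $k\ge1$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:golden}(3), $w_1=G_{\delta_1}$ is $O(\log R)$, so the construction can start. Suppose that $\|w_i\|_\infty\le R_i/2$ for all $i\le k$, and put $W_k=\max_{i\le k}[w_i]_{N_i}$.

Let $D=\sum_{j\in B_k}g(\cdot-y_j)$. Its derivative $D'$ is the sum of the unit masses at the $y_j$, minus $N_k$ times Lebesgue measure. Since $N_k\,\iota_k*\psi_k=R_k/2+\tau_k*\tau_k*w_k$, we have
\[
f_{k+1}-f_k=\tau_k*\tau_k*w_k+A_k+E_k,
\qquad
A_k:=\iota_k*(\psi_kD'),
\qquad
E_k:=\sum_{j\in B_k}\xi^{(k)}_j\one_{I_j}.
\]
The first two terms are the mean of the block, and $E_k$ is its fluctuation. Let $\rho_k=\tau_k*\tau_k*\sigma_{\delta_k}$, an even probability density supported in $[-2\delta_k,2\delta_k]$. Then
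\begin{equation}\label{eq:rec}
w_{k+1}=v_k-\sigma_{\delta_{k+1}}*(H_k+A_k+E_k),
\end{equation}
where
\[
v_k:=G_{\delta_{k+1}}-\rho_k*G_{\delta_{k+1}},
\qquad
H_k:=f_k-\rho_k*f_k.
\]
Put $\kappa_k=g-\rho_k*g$. We have $|\kappa_k|\le1$. Also $\kappa_k$ vanishes outside $[-2\delta_k,2\delta_k]$, because $g$ is linear away from $0$. We now bound the four terms in \eqref{eq:rec}, noting that $H_k$ and $A_k$ may be changed on null sets.

\smallskip
\noindent\textit{Step 1: the new part of $G$.}
By Lemma~\ref{lem:golden}(3),
\[
\|v_k\|_\infty\le2\|G_{\delta_{k+1}}-G_{\delta_k}\|_\infty+2\delta_k\|G_{\delta_k}'\|_\infty\ll\log R.
\]
The function $v_k(\cdot-\alpha)-v_k=\sigma_{\delta_{k+1}}*\kappa_k$ is bounded by $1$ and supported on an arc of length $O(\delta_k)$. So along $N_{k+1}$ consecutive points of an orbit, $v_k$ has variation $O(N_{k+1}\delta_k)=O(R^2)$. Parts (1) and (2) of Lemma~\ref{lem:norm} give $[v_k]_{N_{k+1}}\ll R^2$.

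\smallskip
\noindent\textit{Step 2: the earlier blocks.}
Since $H_1=0$, assume $k\ge2$. By \eqref{eq:seq}, the measure $f_k'$ consists of masses $c_m$ at the points $m\alpha$, where
\[
c=\sum_{1\le i<k}c^{(i)},\qquad c^{(i)}_m=\eps^{(i)}_{m-N_{i-1}}-\eps^{(i)}_m.
\]
The shifted blocks $B_i+N_{i-1}$ are disjoint. Hence each partial sum $c^{(1)}+\dots+c^{(i)}$ is bounded by $1$ and supported in $[0,2N_i)$.

To bound $[c]_{N_{k-1}}$, fix $y$, $\ell$ and $J$. By (G1), the indices $i$ with $N_i\le1/\ell$ together contribute $O(1)$ to $\sum_{m\in J}c_m\chi_\ell(y+m\alpha)$. By \eqref{eq:bits}, each other $i$ contributes $O((1+W_k/R)(N_i\ell)^{2/3})$. These bounds increase geometrically, so $[c]_{N_{k-1}}\ll1+W_k/R$.

Now $H_k(x)=\sum_mc_m\kappa_k(x-m\alpha)$ and $N_{k-1}\delta_k\asymp1$. Parts (4) and (3) of Lemma~\ref{lem:norm} give
\[
\|H_k\|_\infty\ll1,\qquad[H_k]_{N_{k+1}}\ll R^{2/3}(1+W_k/R).
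\]

\smallskip
\noindent\textit{Step 3: the quadrature error.}
The function $D$ has mean zero, and its oscillation is $O(1)$ by (G2). So $|D|\ll1$. The difference $D(x+\alpha)-D(x)$ telescopes to a translate of $g(x)-g(x-N_k\alpha)$. This is $O(1)$ on an arc of length at most $1/N_k$, and $O(1/N_k)$ elsewhere. Therefore $D$ has variation $O(1)$ along $N_k$ consecutive points of an orbit. By Lemma~\ref{lem:norm}(2), $[Dw]_{N_k}\ll[w]_{N_k}$ for every $w$.

Integration by parts gives
\[
A_k=\iota_k'*(D\psi_k)-\tau_k*(D\,\delta_k\psi_k'),
\qquad\text{where}\qquad
\delta_k\psi_k'=R_k^{-1}\,\iota_k'*w_k.
\]
The measure $\iota_k'$ has total variation $2$. Using \eqref{eq:bits} and Lemma~\ref{lem:norm}(3), we get
\[
\|A_k\|_\infty\ll1,\qquad[A_k]_{N_{k+1}}\ll R^{1/3}(1+W_k/R).
\]

\smallskip
\noindent\textit{Step 4: the fluctuation.}
The value $E_k(x)$ is the sum of $\xi^{(k)}_j$ over those $j$ with $j\alpha$ in an arc of length $\delta_k$. So $\|E_k\|_\infty\ll R^{2/3}$ by Lemma~\ref{lem:round}. By \eqref{eq:bits} and parts (4) and (3) of Lemma~\ref{lem:norm}, $[E_k]_{N_{k+1}}\ll R^{4/3}$.

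\smallskip
\noindent\textit{Step 5: closing the induction.}
Adding up, there is an absolute constant $C$ such that
\[
\|w_{k+1}\|_\infty\le CR^{2/3},
\qquad
[w_{k+1}]_{N_{k+1}}\le CR^2+CR^{-1/3}W_k.
\]
For large $R$ the first bound is at most $R_{k+1}/2$, and $CR^{-1/3}\le1/2$. Hence the construction continues forever, and $W_k\le\max(W_1,2CR^2)$ for all $k$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Fix $R$ as in Proposition~\ref{prop:blocks}. From now on, constants may depend on it. Let $n\ge1$ lie in $B_k$, so that $N_k\asymp n$, and put $t=1/N_k$. By \eqref{eq:main},
\[
u_n(x,t)=V_t(x-n\alpha)-\Phi(x)+\int_\TT\iota_k(s)\sum_{j\in B_k,\ j<n}\eps_jL_t'(x-s-y_j)\,ds,
\]
where $\Phi=L_t'*(G-f_k)$.

The first term is at most $\frac12\log n+O(1)$ by Lemma~\ref{lem:golden}(2). The integral is $O(\delta_kN_k[\eps^{(k)}]_{N_k})=O(1)$ by Lemma~\ref{lem:norm}(5), \eqref{eq:bits} and Proposition~\ref{prop:blocks}.

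With $c$ as in Step~2 (and $c=0$ if $k=1$), we have $\Phi=V_t-\sum_mc_mL_t(\cdot-m\alpha)$. So $\|\Phi''\|_\infty\ll N_k^2$ by Lemma~\ref{lem:golden}(1) and (G1). Since $\sigma$ is even, Taylor's formula gives
\[
\Phi=\sigma_{\delta_k}*\Phi+O(\delta_k^2N_k^2)=L_t'*w_k+O(1).
\]
This is $O(1)$ by Lemma~\ref{lem:norm}(5) and Proposition~\ref{prop:blocks}. Thus $u_n(x,t)\le\frac12\log n+O(1)$ for all $x$, and \eqref{eq:max} gives $M_n\ll\sqrt n$.
\end{proof}

\section{No sequence grows more slowly}\label{sec:lower}

Summing $u_n(x_n,t)$ over $n$ gives $\frac12\log(1/t)$ per term, minus an energy. On the whole circle we can only control this energy when $t$ is well above $1/N$. To reach $t\asymp1/N$, we pass to a short arc on which the points behave at least as well as average, and start again.

\subsection{Statement and reformulation}

\begin{theorem}\label{thm:lower}
There is an absolute constant $C$ such that, for every sequence on the unit circle and every $N\ge1$,
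\[
\frac1N\sum_{0\le n<N}\log M_n\ge\frac12\log N-C.
\]
\end{theorem}

Since $M_0=1\le M_N$, this gives the form stated in the abstract. Define
\[
h_n(x,t):=\log M_n-u_n(x,t),\qquad s_n(t):=h_n(x_n,t).
\]
The function $h_n$ is nonnegative and harmonic on the half-plane $t>0$. So Harnack's inequality gives
\begin{equation}\label{eq:harnack}
0\le s_n(r)\le(r/t+t/r)\,s_n(t)\qquad(r,t>0).
\end{equation}
Let $P_t(x)=\sum_{m\in\ZZ}e^{-2\pi|m|t}e(mx)$ be the Poisson kernel. For $t\le1$ we have $P_t(0)\ge1/(\pi t)$, $P_t(x)\asymp t(t+\|x\|)^{-2}$, and $|P_t^{(p)}(x)|\ll_p t(t+\|x\|)^{-2-p}$. For a function $\varphi$ on $\TT$ write
\[
\Delta_n(\varphi):=\sum_{j<n}\varphi(x_j)-n\int_\TT\varphi.
\]
Since $\partial_tL_t=\pi(P_t-1)$,
\begin{equation}\label{eq:deriv}
-s_n'(t)=\pi\Delta_n\big(P_t(x_n-\cdot)\big).
\end{equation}

The function $h_n$ is the Poisson integral of its boundary function $h_n(\cdot,0)\ge0$. The latter has mean $\log M_n$, and its $m$th Fourier coefficient is $\frac1{2|m|}\sum_{j<n}e(-mx_j)$ for $m\ne0$. In particular
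\begin{equation}\label{eq:power}
\Big|\sum_{j<n}e(mx_j)\Big|\le2m\log M_n\qquad(m\ge1).
\end{equation}
The next lemma is a local form of this inequality.

\begin{lemma}\label{lem:bump}
Let $0<r\le1$, and let $\varphi\in C^\infty(\TT)$ be supported within distance $2r$ of $x_n$. If $|\varphi|\le A$ and $|\varphi''|\le A/r^2$, then $|\Delta_n(\varphi)|\ll A\,s_n(r)$.
\end{lemma}

\begin{proof}
We have $\Delta_n(\varphi)=\int h_n(y,0)\Lambda\varphi(y)\,dy$, where $\Lambda$ is the Fourier multiplier $2|m|$. Explicitly,
\[
\Lambda\varphi(y)=\int_\TT\frac{2\varphi(y)-\varphi(y+v)-\varphi(y-v)}{2\sin^2\pi v}\,dv.
\]
This is $O(A/r)$ everywhere, and it is $O(Ar/\|y-x_n\|^2)$ when $\|y-x_n\|>4r$. Hence $|\Lambda\varphi(y)|\ll A\,P_r(x_n-y)$.
\end{proof}

\subsection{Passing to a shorter arc}

Let $Q$ be a large absolute constant, and fix $N\ge Q$. Implied constants do not depend on $Q$. Put $\ell_0=1$. As long as $N\ell_i\ge1$, let $\eta_i$ be the largest integer power of two with $\eta_i\le(N\ell_i)^{-1/100}$, and put $\ell_{i+1}=\eta_i^6\ell_i$. If $N\ell_i\ge Q$, then $2\eta_i\le\eta_{i+1}\le\eta_i^{9/10}$.

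A \emph{window of level $i$} consists of a half-open arc $W$ of length $\ell_i$ and an integer $T\le N$ such that the set $J=\{n<T:x_n\in W\}$ is nonempty. Its \emph{density} is $|J|/(N\ell_i)$, and its \emph{cost} is
\[
\frac1{|J|}\sum_{n\in J}\big(s_n(\ell_{i+1})+\eta_is_n(\ell_i)\big).
\]
Costs are nonnegative.

\begin{proposition}\label{prop:zoom}
Let $N\ell_i\ge Q$. Suppose a window of level $i$ has density $\rho\ge1/2$ and cost $\gamma\le\log(N\ell_i)$. Then some window of level $i+1$ has density at least $(1-\sqrt{\eta_i})\rho$ and cost at most
\[
\gamma-\tfrac12\log(\ell_{i+1}/\ell_{i+2})+\sqrt{\eta_i}.
\]
\end{proposition}

\begin{proof}
Write $\eta=\eta_i$, $\lambda=\log(1/\eta)$, and $(d,\ell,\ell')=(\ell_i,\ell_{i+1},\ell_{i+2})$. Then $\ell=\eta^6d$ and $\ell'\ge\eta^{12}d$. The hypotheses give $\gamma\ll\lambda$ and
\begin{equation}\label{eq:hyp}
|J|\gg\eta^{-100},\qquad
\sum_{n\in J}s_n(\ell)\le\gamma|J|,\qquad
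\sum_{n\in J}s_n(d)\le\eta^{-1}\gamma|J|.
\end{equation}

\smallskip
\noindent\textit{Step 1: a good time to stop.}
Among the last $\lceil\eta|J|\rceil$ elements of $J$ there is one, $T'$, with $s_{T'}(d)\le\eta^{-2}\gamma\ll\eta^{-3}$. Put $J'=J\cap[0,T')$, so that $|J'|=(1-O(\eta))|J|$.

Cut $W$ into $\eta^{-6}$ \emph{short arcs} of length $\ell$. The indicator of a short arc lies between two smooth bumps with integrals $(1+O(\eta))\ell$ and second derivatives $O((\eta\ell)^{-2})$. Apply Lemma~\ref{lem:bump} to them with $n=T'$, $r=d$ and $A\ll\eta^{-14}$. It shows that each short arc contains $x_n$ for $(1+O(\eta))T'\ell+O(\eta^{-17})$ values of $n\in J'$. These counts add up to $|J'|$, so each of them is
\begin{equation}\label{eq:count}
(1+O(\eta))\,\eta^6|J|.
\end{equation}

\smallskip
\noindent\textit{Step 2: a local identity.}
Let $W^\circ$ be $W$ with $\eta^{-5}$ short arcs removed from each end. Choose a smooth $\theta:\TT\to[0,1]$ that is supported in $W$, equals $1$ on $W^\circ$, and satisfies $|\theta^{(p)}|\ll_p(\eta d)^{-p}$. Fix $t\in[\ell',\ell]$ and put
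\[
b:=\theta\cdot(P_t*\theta),
\qquad
\Gamma(x,y):=\theta(x)\theta(y)P_t(x-y)-\frac{b(x)b(y)}{\int b}.
\]
Here $0\le b\le1$, $|b^{(p)}|\ll_p(\eta d)^{-p}$ and $\int b\gg d$. The kernel $\Gamma$ is symmetric, is supported in $W\times W$, and has mean zero in each variable. Therefore
\begin{equation}\label{eq:local}
\sum_{j,n<T'}\Gamma(x_n,x_j)=\sum_{n\in J'}\Gamma(x_n,x_n)+2\sum_{n\in J'}\Delta_n\big(\Gamma(x_n,\cdot)\big).
\end{equation}

The left side is the result of applying $\Delta_{T'}$ to $\Gamma$ in both variables. We have $|\partial_x^p\partial_y^q\Gamma|\ll t^{-1-p-q}$ for $p,q\le2$. So two applications of Lemma~\ref{lem:bump} with $r=d$ show that the left side is
\[
\ll t^{-1}(d/t)^4s_{T'}(d)^2\ll t^{-1}\eta^{-54}\ll\eta|J|/t.
\]
On the diagonal, $\Gamma(x,x)\ge\theta(x)^2/(\pi t)-O(\eta/t)$.

\smallskip
\noindent\textit{Step 3: removing the cutoff.}
For $n\in J'$ put $\varphi_n(y)=(\theta(y)-\theta(x_n))P_t(x_n-y)$. By \eqref{eq:deriv},
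\begin{equation}\label{eq:split}
\Delta_n\big(\Gamma(x_n,\cdot)\big)=-\frac{\theta(x_n)^2}{\pi}s_n'(t)+\theta(x_n)\Delta_n(\varphi_n)-\frac{b(x_n)}{\int b}\Delta_n(b).
\end{equation}
By Lemma~\ref{lem:bump}, the last term is $O(\eta^{-2}s_n(d)/d)=O(\eta^4s_n(d)/t)$.

For the middle term, use a smooth dyadic partition of unity around $x_n$, with radii $r=t,2t,4t,\ldots\le1$. The piece of $\varphi_n$ at radius $r$ is supported where $\|y-x_n\|\le2r$, and also where $\|y-x_n\|\ge r/2$ if $r>t$. It satisfies the hypotheses of Lemma~\ref{lem:bump} with
\[
A\ll\eta^{-2}\min(1,r/d)\,t/r^2.
\]
For $r\le2d$ this follows from the bounds on the derivatives of $\theta$ and $P_t$. For $r>2d$ it holds because $\theta$ vanishes on the support of the piece. Using \eqref{eq:harnack} and $t\le\ell$, we get
\[
|\Delta_n(\varphi_n)|
\ll\eta^{-2}s_n(\ell)\sum_r\min\Big(1,\frac rd\Big)\frac t{r^2}\Big(\frac\ell r+\frac r\ell\Big)
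\ll\eta^{-2}s_n(\ell)\Big(\frac\ell{dt}+\frac{\lambda t}{d\ell}\Big)
\ll\frac{\eta^4\lambda\,s_n(\ell)}t.
\]
By \eqref{eq:hyp}, the last two terms of \eqref{eq:split} sum over $J'$ to $O(\eta|J|/t)$. So \eqref{eq:local} becomes
\[
\sum_{n\in J'}\theta(x_n)^2\Big(\frac1{2t}-s_n'(t)\Big)\le O(\eta|J|/t).
\]

\smallskip
\noindent\textit{Step 4: choosing the arc.}
Integrating over $t\in[\ell',\ell]$ and using \eqref{eq:hyp} gives
\[
\sum_{n\in J'}\theta(x_n)^2\Big(s_n(\ell')+\frac12\log\frac\ell{\ell'}\Big)\le\big(\gamma+O(\eta\lambda)\big)|J|.
\]
All terms are nonnegative, so we may restrict the sum to $J^\circ=\{n\in J':x_n\in W^\circ\}$. By \eqref{eq:count}, $|J^\circ|=(1-O(\eta))|J|$. Using \eqref{eq:hyp} again, the average of $s_n(\ell')+\eta_{i+1}s_n(\ell)$ over $J^\circ$ is at most
\[
\gamma-\tfrac12\log(\ell/\ell')+O(\eta_{i+1}\lambda).
\]
Some short arc in $W^\circ$ has an average no larger. This arc and $T'$ form a window of level $i+1$, and its density is $(1+O(\eta))\rho$ by \eqref{eq:count}. For large $Q$, both error terms are at most $\sqrt\eta$.
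\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Write $\frac1N\sum_{n<N}\log M_n=\frac12\log N-K$. We must bound $K$ from above. Since $M_n\ge1$, we may assume that $N$ is large and that $K\ge2$.

There is an integer $T\in[(1-\eta_0)N,N)$ with $\log M_T\le\eta_0^{-1}\log N$. Take $t=\ell_1=\eta_0^6$. By the symmetry of $L_t$, together with \eqref{eq:L} and \eqref{eq:power},
\[
2\sum_{n<T}u_n(x_n,t)
=-TL_t(0)-\sum_{m\ge1}\frac{e^{-2\pi mt}}m\Big|\sum_{j<T}e(mx_j)\Big|^2
\ge T\log\frac1{2\pi t}-O(\eta_0^{-14}\log^2N).
\]
The error is $o(N)$. Also $s_n(1)\le2\log M_n$, because $P_1\le2$. So $(\TT,T)$ is a window of level $0$ with density at least $9/10$. Since $\frac12\log2\pi<1$, its cost is at most
\[
(1+O(\eta_0))\big(\tfrac12\log N-K\big)+\tfrac12\log(2\pi\ell_1)+o(1)\le\tfrac12\log(N\ell_1)-K+1.
\]

Let $I$ be the first index with $N\ell_I<Q$. The numbers $\eta_i$ with $i<I$ increase geometrically and are at most $Q^{-1/100}$. Hence $\sum_{i<I}\sqrt{\eta_i}\le1/10$ if $Q$ is large. By Proposition~\ref{prop:zoom} and induction, for each $i\le I$ there is a window of level $i$ with
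\[
\text{density}\ \ge\frac9{10}\prod_{i'<i}(1-\sqrt{\eta_{i'}}),
\qquad
\text{cost}\ \le\frac12\log(N\ell_{i+1})-K+1+\sum_{i'<i}\sqrt{\eta_{i'}}.
\]
Indeed, for $i<I$ these bounds imply the hypotheses of the proposition. The cost at level $I$ is nonnegative, so $K\le\frac12\log Q+2$.
\end{proof}

\end{document}
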